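\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\dcl}{\operatorname{dcl}^{\rm eq}}
\newcommand{\acl}{\operatorname{acl}^{\rm eq}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\GL}{\operatorname{GL}}
\def\NN{{\mathbb N}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\fm{{\mathfrak m}}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{maintheorem}[subsubsection]{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

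\begin{document}

\title[Imaginaries in subanalytic $p$-adic fields]
{Elimination of imaginaries for subanalytic equivalence relations on $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classes of a semi-algebraic equivalence relation on a $p$-adic field can be coded by points and lattices. This is known to fail for subanalytic relations. We prove that the only obstruction is the absence of a cross-section: the subanalytic structure, expanded by the map $x\mapsto\varpi^{\ord x}$, eliminates imaginaries in the geometric sorts. In the subanalytic structure itself, every quotient maps to a power of the value group with fibers that embed definably in the geometric sorts. The main tool is a rectification theorem for analytic vector fields along a valuation, valid in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

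Once the classes of a $p$-adic equivalence relation are labelled by points and lattices, counting them becomes a problem of $p$-adic integration. Hrushovski, Martin and Rideau \cite{HMR}, building on \cite{HHM1}, found such labels for all semi-algebraic relations and deduced the rationality of their Poincar\'e series. For the subanalytic sets of Denef and van den Dries \cite{DD} these labels need not exist, as Haskell, Hrushovski and Macpherson discovered in \cite{HHM2}. The analytic rationality theorems of Cluckers \cite[Appendix]{HMR} and of Nguyen \cite{Ng} therefore take another route: they select multiballs inside the classes and count the quotient without describing it. The later classifications of imaginaries in \cite{HR} and \cite{RV} do not cover analytic structure, and to our knowledge no description of the subanalytic quotients has been given.

In this paper we describe these quotients, for every finite extension of $\QQ_p$. It turns out that no new sort is needed. What is missing is a choice of field elements with prescribed valuations.

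\subsection{}

Let us first recall the semi-algebraic theorem and the counterexample. Fix a finite extension $k$ of $\QQ_p$, with valuation $\ord$, valuation ring $R$ and uniformizer $\varpi$. The \emph{geometric sorts} are $k$ and the sets $\GL_n(k)/\GL_n(R)$ of lattices in $k^n$. A structure on $k$ \emph{eliminates imaginaries in the geometric sorts} if the classes of each definable equivalence relation are the nonempty fibers of a definable map to a finite product of these sorts.

\begin{thm}[\cite{HMR}]\label{hmr}
The valued field $k$, with constants for its elements, eliminates imaginaries in the geometric sorts. In particular, in any elementary extension, every semi-algebraic set and every finite set of geometric tuples has a code in these sorts.
\end{thm}

Let $\cL$ be the subanalytic language. It adds to the language of valued fields a symbol for each restricted power series over $k$, interpreted on $R^n$ and extended by zero. By \cite{HHM2}, the field $\QQ_p$ does not eliminate imaginaries in the geometric sorts for $\cL$.

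The counterexample is built from translates of the graph of the exponential. To see the difficulty, let $p$ be odd and consider the cosets of
$$
\{(t,\exp t)\mid t\in p\ZZ_p\}\subset\QQ_p\times\QQ_p^\times .
$$
The coset of $(x,y)$ determines $\ord y$. If an element $u$ with $\ord u=\ord y$ is given, then the coset is coded by the residue of $y/u$ together with $x-\log(y/u)$. But there is no subanalytic way to choose $u$ from its valuation.

Any analytic differential equation gives similar relations, whose classes are small pieces of its solutions, or tubes around such pieces. One might thus expect that new sorts are needed for each equation.

\subsection{}

We show that all these relations behave like the example. Let $\cL^+$ be $\cL$ together with the cross-section
$$
\cs(x)=\varpi^{\ord x},\qquad \cs(0)=0,
$$
which was already part of the language of Ax and Kochen \cite{AK}.

\begin{maintheorem}\label{main1}
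The $\cL^+$-structure $k$ eliminates imaginaries in the geometric sorts.
\end{maintheorem}

Without the cross-section, the result takes the following form.

\begin{maintheorem}\label{main2}
Let $\sim$ be an $\cL$-definable equivalence relation on $X\subset k^n$. There exist an $\cL$-definable map $\gamma:X\to\ZZ^m$ which is constant on the classes, and an $\cL$-definable map $f$ from $X\times(k^\times)^m$ to a finite product of geometric sorts, such that
$$
x\sim x'\iff f(x,u)=f(x',u)
$$
whenever $\gamma(x)=\gamma(x')=(\ord u_1,\dots,\ord u_m)$.
\end{maintheorem}

By \cite{HHM2} the parameter $u$ cannot be omitted. Both theorems concern a fixed field $k$. We make no claim of uniformity in $p$, and the proof uses characteristic zero in an essential way.

The idea is to find coordinates, depending only on $u$, in which a canonical piece of a given class becomes semi-algebraic. Theorem \ref{hmr} then provides the code. The vector fields tangent to the piece form a lattice which is closed under brackets. We straighten the long directions of this lattice and approximate by polynomials in the short ones. For the straightening we need first integrals of an arbitrary analytic vector field, also very close to its singularities. These are supplied by Theorem \ref{rect}, whose proof uses valued differential fields and no resolution of singularities.

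Section \ref{sec:lang} collects what we need about the models of the subanalytic theory. Section \ref{sec:rect} is devoted to the rectification theorem. In Section \ref{sec:proof} we state a more precise coding theorem and prove the main results.

\section{Subanalytic languages and their models}\label{sec:lang}

\subsection{}

After recalling the known facts in Section \ref{sec:facts}, we describe simple extensions of models in Section \ref{sec:simple} and derivations on them in Section \ref{sec:der}. The cross-section is added in Section \ref{sec:cs}. These arguments are of a standard kind.

\subsection{The subanalytic theory}\label{sec:facts}

Let $\cT$ be the $\cL$-theory of $k$. Unless stated otherwise, a \emph{model} is a model of $\cT$, and definable means $\cL$-definable with parameters. Every model contains $k$. We keep the notation $\ord$ and $R$ in any model $K$, and write $E\langle x\rangle$ for the definable closure of $E$ and $x$ in $K$. We use the following facts.

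\begin{itemize}
\item[(A1)] The theory $\cT$ eliminates quantifiers in the language with the field operations, the restricted analytic functions and the predicates for $n$-th powers. A definable function on $k^n$ is locally analytic outside a nowhere dense definable set. See \cite{DD}, \cite{Cl}.
\item[(A2)] Definable subsets of $K$ are semi-algebraic, and there are definable Skolem functions, so that $E\langle x\rangle$ is a model. Definable closure is a pregeometry; the words independent, basis and dimension refer to it. A tuple is independent over $E$ if and only if every $E$-definable set containing it is a neighbourhood of it. See \cite{DHM}, \cite{HM}.
\item[(A3)] For a definable $G:K\to K$ there are a finite set $C$ and $m\in\NN$ such that $\ord G$ is constant on every ball $a+bR$ for which $a+\varpi^{-m}bR$ is disjoint from $C$. This follows from cell decomposition \cite{Cl}.
\item[(A4)] A relatively algebraically closed subfield of $K$ which contains $k$ and is closed under the restricted analytic functions is an elementary submodel. This follows from the description of definable functions by terms and henselian roots in \cite{CLR}, \cite{CL}.
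\end{itemize}

Let $\cO=R[1/p]$ be the ring of \emph{finite} elements of $K$, let $\fm$ be its maximal ideal of \emph{infinitesimals}, and let $v$ be the corresponding valuation. Since $k$ is locally compact, $\cO=k\oplus\fm$. The value group $vK$ is divisible. Write $k\{Z\}$ for the ring of power series converging near $0$. Such series can be evaluated at infinitesimal tuples.

A subfield containing $k$ and closed under these evaluations is closed under the restricted analytic functions. By the implicit function theorem it is henselian for $v$, and its residue field $k$ has characteristic zero. So (A4) gives a criterion that we use repeatedly.

\begin{lem}\label{crit}
A subfield $E\supset k$ of $K$ which is closed under convergent series, and for which $vE$ is divisible, is an elementary submodel. \qed
\end{lem}

\subsection{Simple extensions}\label{sec:simple}

For a model $E$, let $\cO_E\{Z\}\subset \cO_E[[Z]]$ be the ring of series $f(\epsilon,Z)$ with $f\in k\{Y,Z\}$ and $\epsilon$ an infinitesimal tuple in $E$. The reduction of $h=f(\epsilon,Z)$ is $\bar h=f(0,Z)$. Put $E\{Z\}=E\cdot\cO_E\{Z\}$.

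\begin{lem}\label{series}
Every nonzero $f\in E\{Z\}$ equals $ch$, where $c$ is one of its coefficients, $h\in\cO_E\{Z\}$ and $\bar h\neq0$. The function on infinitesimal tuples given by $f$ depends only on the formal series, and it does not vanish at any point together with all its derivatives. In one variable, $f$ is a unit of $E\{Z\}$ times a polynomial.
\end{lem}

\begin{proof}
By noetherianity, a series $\sum_\alpha f_\alpha(Y)Z^\alpha\in k\{Y,Z\}$ can be written as
$$
\sum_{|\alpha|<N}f_\alpha(Y)\bigl(Z^\alpha+r_\alpha(Y,Z)\bigr)
$$
with $r_\alpha$ convergent and of order at least $N$ in $Z$; see \cite[Lemma 1.4]{DD}. If all these $f_\alpha(\epsilon)$ vanish, so does the function. Otherwise divide by one of least valuation; the ratios lie in $k\oplus\fm$. Some derivative of the resulting $h$ has a constant term outside $\fm$, and so vanishes nowhere. The last assertion is Weierstrass preparation.
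\end{proof}

The units of $E\{Z\}$ are the series $ch$ with $\bar h(0)\neq0$. The next lemma is modelled on \cite[Section 3]{DMM}.

\begin{lem}\label{simple}
Let $E\prec K$ and $y\in K\setminus E$.
\begin{enumerate}
\item Suppose that $v(y-E)$ has no largest element. Given finitely many nonzero elements of $E\langle y\rangle$, there are $a,b\in E$ with $v(y-a)>v(b)$ such that each of them is the value at $(y-a)/b$ of a unit of $E\{Z\}$. The same then holds for all $a',b'\in E$ with $v(y-a')>v(b')\geq v(b)$. In particular, $vE\langle y\rangle=vE$.
\item Call an element of $K^\times$ a \emph{monomial} if a positive power of it lies in the group generated by $E^\times$ and the $y-a$, $a\in E$. In all cases, every nonzero element of $E\langle y\rangle$ has the form
$$
m\cdot h(m_1,\dots,m_r),\qquad h\in k\{Z\},\quad h(0)\neq0,
$$
with $m$ a monomial and the $m_i$ infinitesimal monomials. If $v(y)\notin vE$, only $a=0$ is needed, and $vE\langle y\rangle=vE+\QQ v(y)$.
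\end{enumerate}
\end{lem}

\begin{proof}
(1) Passing from $(a,b)$ to $(a',b')$ substitutes $\epsilon+\eta Z$ for $Z$, with $\epsilon\in\fm$ and $\eta\in\cO$. This preserves units. Hence the elements $f((y-a)/b)$, for all $f\in E\{Z\}$ and all pairs $(a,b)$, form a ring $L$.

The field $E$ has no proper immediate algebraic extension. So, by \cite{Ka}, for each $\rho$ algebraic over $E$ there is $a\in E$ with $v(y-a)>v(y-\rho)$. Thus any nonzero polynomial in $y$ is given by a unit, for a suitable pair. By Lemma \ref{series} the same holds for every nonzero element of $L$. It follows that $L$ is a field with value group $vE$, closed under convergent series. Lemma \ref{crit} gives $L=E\langle y\rangle$.

(2) By (1) we may assume that $v(y-E)$ has a largest element. Since the residue field is $k$, that element is not in $vE$. After a translation, $v(y)\notin vE$, and we use only the monomials with $a=0$. Let $L$ consist of $0$ and the elements of the stated form. By Lemma \ref{crit} it suffices to prove that $f(m_1,\dots,m_r)\in L$ for every $f\in k\{Z\}$, because this gives closure under sums and under convergent series.

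The monomials modulo $E^\times$ form a torsion-free group of rank one. So all $m_i$ lie in $E^\times z^{\ZZ}$ for one monomial $z\notin E$. As $vE$ is divisible, there are infinitesimals $U\in Ez$ and $V\in Ez^{-1}$ such that each $m_i$ is an element of $\cO_E$ times a nonnegative power of $U$ or of $V$. Since $UV\in\fm_E$, we can write
$$
f(m_1,\dots,m_r)=f_1(U)+Vf_2(V),\qquad f_1,f_2\in E\{Z\}.
$$
Monomials with different exponents of $z$ have different valuations. By Lemma \ref{series} both summands therefore lie in $L$. If both are nonzero, their leading monomials have exponents $\geq0$ and $<0$ respectively. Factoring out the dominant one shows that the sum lies in $L$.
\end{proof}

In particular, if a model has finite dimension over $k$, then its value group has finite dimension over $\QQ$.

\subsection{Derivations and coarsenings}\label{sec:der}

For $E\prec K$, a \emph{derivation} $\partial:E\to K$ is a map such that
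$$
\partial\, G(a)=\sum_i\frac{\partial G}{\partial x_i}(a)\,\partial a_i
$$
whenever $G$ is a locally analytic definable function on an open subset of $k^n$ and $a\in E^n$ lies in its domain (compare \cite{FK}). By (A1) and (A2), derivations correspond bijectively to arbitrary choices of values on a basis of $E$ over $k$. The kernel of a derivation is a model, whose elements are called \emph{constants}. A derivation of $F$ \emph{over} $E$ is a derivation $F\to F$ which vanishes on $E$.

A \emph{coarsening} is a valuation $w$ whose ring $\cO_w$ contains $\cO$. Its maximal ideal is $\fm_w$. We allow $w=v$, and we allow $w$ to be trivial. A derivation is \emph{$w$-monotone} if $w(\partial g)\geq w(g)$ for all $g$.

\begin{lem}\label{mono}
Let $\partial:E\langle y\rangle\to K$ be a derivation which is $w$-monotone on $E$. If $w(\partial(y-a))\geq w(y-a)$ for all $a\in E$, then $\partial$ is $w$-monotone.
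\end{lem}

\begin{proof}
The elements $g$ with $\partial g/g\in\cO_w$ form a group which contains the monomials. By the chain rule it contains the elements $h(m_1,\dots,m_r)$ of Lemma \ref{simple}(2).
\end{proof}

Any two models $E$ and $\kappa$ can be embedded in a common model so that the type of $\kappa$ over $E$ is finitely satisfiable in $k$. We then say that $\kappa$ is \emph{residual} over $E$. The coarsening $w$ with ring $\cO_w=\kappa\cdot\cO$ is trivial on $\kappa$ and agrees with $v$ on $E$.

\begin{lem}\label{residual}
Let $\kappa$ be residual over $E$. Every nonzero element of $E\langle\kappa\rangle$ lies in $E^\times\kappa^\times(1+\fm_w)$. Thus $w$ has value group $vE$ and residue field $\kappa$ on $E\langle\kappa\rangle$. A basis of $\kappa$ over $k$ is independent over $E$. A derivation of $E\langle\kappa\rangle$ which is $w$-monotone on $E$ and maps $\kappa$ into $\kappa$ is $w$-monotone.
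\end{lem}

\begin{proof}
Adjoin a basis of $\kappa$ one element at a time, and consider a step from $\kappa_1$ to $\kappa_2=\kappa_1\langle y\rangle$. By induction, $E\langle\kappa_1\rangle$ has residue field $\kappa_1$. For $a\in E\langle\kappa_1\rangle$ it follows that $w(y-a)=\min(0,w(a))$, and that $y-a$ lies in $\cG=E^\times\kappa_2^\times(1+\fm_w)$. This gives independence, and monotonicity by Lemma \ref{mono}.

The group $\cG$ contains all roots of its elements which exist in the ambient model. Indeed, $vE$ and $1+\fm_w$ are divisible, and $\kappa_2$ is relatively algebraically closed. So $\cG$ contains the monomials. Finally, $h(m_1,\dots,m_r)$ is congruent modulo $\fm_w$ to the value of $h$ at the residues of the $m_i$, which lies in $\kappa_2^\times$. We conclude by Lemma \ref{simple}(2).
\end{proof}

\subsection{The cross-section}\label{sec:cs}

Let $\cT^+$ be $\cT$ together with the axioms that $\cs$ is multiplicative, preserves $\ord$, is trivial on $R^\times$ and fixes $\varpi$.

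\begin{lem}\label{qe}
With symbols for all $\cL$-definable functions on $k$, the theory $\cT^+$ is universally axiomatized and eliminates quantifiers. Hence it is the $\cL^+$-theory of $k$, it has definable Skolem functions, and its definable functions are piecewise given by terms.
\end{lem}

\begin{proof}
The substructures are the $\cL$-elementary submodels closed under $\cs$, and they are models of $\cT^+$. Let $E$ be a proper substructure of $K$, embedded in a sufficiently saturated model $K_1$. We extend the embedding. If $vE=vK$, then $\cs(K)\subset E$, and any $\cL$-elementary extension will do.

Otherwise take $y=\cs(y)\in K^\times$ with $v(y)\notin vE$. Take $y_1=\cs(y_1)\in K_1$ such that $\ord y$ and $\ord y_1$ have the same Presburger type over $\ord E^\times$. The class of $y$ modulo $n$-th powers is determined by $\ord y$ modulo $n$. So $y$ and $y_1$ have the same $\cL$-type over $E$, by (A2). For $g\in E\langle y\rangle^\times$, Lemma \ref{simple} shows that $\cs(g)$ is a $j$-th root of some $\cs(a)y^i$ with $a\in E$. It is the only such root which, for every $n$, is a power of $\varpi$ times an $n$-th power. Hence $E\langle y\rangle$ is closed under $\cs$, and the embedding $y\mapsto y_1$ respects $\cs$.
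\end{proof}

A \emph{standard ball} in $K^d$ is a set $a+\varpi^mR^d$ with $a\in k^d$ and $m\in\ZZ$. A function $G$ on a standard ball $U$ is \emph{convergent} if each $a\in U\cap k^d$ lies in a standard ball on which
\begin{equation}\label{eq:conv}
G(a+z)=c\,f(\epsilon,z),\qquad c\in K,\quad f\in k\{Y,Z\},\quad\epsilon\text{ infinitesimal}.
\end{equation}
By Lemma \ref{series} we may suppose that $c=0$ or $f(0,Z)\neq0$. Since $U\cap k^d$ is compact, convergent functions are $\cL$-definable. If $G$ takes only finite values, then $c\in\cO$. In this case $G$ can be substituted into convergent functions, and the preimage under $G$ of a standard ball is a finite union of standard balls.

\begin{lem}\label{generic}
Let $G:K^d\to K$ be definable in a model of $\cT$ or of $\cT^+$. Every standard ball contains a standard ball on which $G$ is convergent and $\ord G$ is constant. In particular, if finitely many definable sets cover a standard ball, then one of them contains a standard ball.
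\end{lem}

\begin{proof}
Call $G$ good if every standard ball contains one on which \eqref{eq:conv} holds with $c=0$ or $f(0)\neq0$. A convergent function is good, because a nonzero series over $k$ does not vanish on an open set. So good functions are closed under the field operations and the restricted analytic functions. On a small enough standard ball, the order of a good function and its class modulo $n$-th powers are constant. By (A1), characteristic functions of $\cL$-definable sets are good.

If $G$ is $\cL$-definable and $G^j$ is good, then $G$ is good, since the choice among the $j$-th roots is a finite definable partition. By Lemma \ref{crit} and compactness, every $\cL$-definable function is obtained piecewise by the operations just listed. For $\cT^+$, use Lemma \ref{qe} and induction on terms: $\cs(G)$ is constant wherever $\ord G$ is.
\end{proof}

\section{Rectification of derivations}\label{sec:rect}

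\subsection{}

A derivation of $E\langle x\rangle$ over $E$ is the germ at $x$ of an $E$-definable vector field. The following theorem says that this vector field becomes $\partial/\partial s$ in suitable $E$-definable coordinates, provided that $x$ adds no new values.

\begin{thm}\label{rect}
Let $E\prec F$ be an extension of finite dimension with $vE=vF$, and let $\delta\neq0$ be a derivation of $F$ over $E$, with kernel $F_0$. Then there is $s\in F$ with $\delta s=1$ and $F=F_0\langle s\rangle$.
\end{thm}

We will obtain $F_0$ by following the formal flow
$$
\exp(S\delta)g=\sum_{j\geq0}\frac{\delta^jg}{j!}S^j
$$
up to a transversal. The difficulty is to prove that the flow converges for a long enough time. Our source of convergence is the $p$-adic Cauchy theorem, in the following form.

\begin{lem}\label{cauchy}
Let $z$ be an infinitesimal tuple in a model $M$, and let $\partial$ be a derivation of $M$ with $\partial z_i=H_i(z)$, where $H_i\in k\{Z\}$. Then $\exp(S\partial)f(z)\in M\{S\}$ for all $f\in k\{Z\}$.
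\end{lem}

\begin{proof}
The operator $H=\sum H_i\,\partial/\partial Z_i$ is bounded on the Tate algebra of a small polydisc, and $|j!|\geq|p|^j$. So $\sum_j H^jf\cdot S^j/j!$ lies in $k\{Z,S\}$.
\end{proof}

In Sections \ref{sec:M} and \ref{sec:D} we reduce to this situation. The argument follows the theory of differential-henselian fields with monotone derivation, due to Scanlon \cite{Sc} and developed in \cite[Chapter 7]{ADH}; see \cite{KP} for an o-minimal version. The additional point is that, over $k$, the solutions given by the differential Hensel lemma have convergent flows. Theorem \ref{rect} is deduced in Section \ref{sec:flow}.

\subsection{A spherically complete extension}\label{sec:M}

Until the end of Section \ref{sec:D}, let $F'$ be a model with a $v$-monotone derivation $\partial$, such that every element of $vF'$ is the value of a constant.

\begin{lem}\label{M}
There are an extension $(M,\partial)$ of $(F',\partial)$, with field of constants $C$, and a nonzero infinitesimal $\theta\in C$ with the following properties, where $\cO_w=\cO[1/\theta]$.
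\begin{enumerate}
\item The valuation $w$ agrees with $v$ on $F'$, one has $wM=wC$, and $\partial$ is $w$-monotone.
\item The valued field $(M,w)$ is spherically complete.
\item One has $\cO_w=\kappa\oplus\fm_w$ for a submodel $\kappa$ stable under $\partial$, on which every nonzero linear differential operator over $\kappa$ is surjective.
\item The model $\kappa$ is obtained from $k\langle\theta\rangle$ by successively adjoining solutions of inhomogeneous linear differential equations, with their derivatives.
\end{enumerate}
\end{lem}

\begin{proof}
Start from $k\langle\theta\rangle$ with the zero derivation. To solve a linear equation of order $d\geq1$ over the current stage, adjoin independent elements $t_0,\dots,t_{d-1}$ such that $k\langle t_0,\dots,t_{d-1}\rangle$ is residual over that stage. Put $\partial t_i=t_{i+1}$ for $i<d-1$, and define $\partial t_{d-1}$ by the equation. By Lemma \ref{residual}, all elements remain in $\cO[1/\theta]$. A transfinite iteration gives $\kappa$. Now make $\kappa$ residual over $F'$. By the same lemma, $F'\langle\kappa\rangle$ has all the required properties except (2).

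Let $M$ be maximal among the $w$-immediate elementary extensions of $F'\langle\kappa\rangle$. Suppose that a nest of $w$-balls has no point in $M$, and take a point $y$ of the nest in a larger model. Then $w(y-M)$ has no largest element, and Lemma \ref{simple}(1) applies. After passing to a pair with $w(b')>w(b)$, the value of a unit lies in $M^\times(1+\fm_w)$. So $M\langle y\rangle$ is $w$-immediate over $M$, a contradiction. This proves (2).

It remains to extend $\partial$. Suppose that it has been extended to a $w$-monotone derivation $M_1\to M$, and let $y\in M\setminus M_1$. The balls $\partial a+(y-a)\cO_w$, for $a\in M_1$, meet pairwise. Choose $\partial y$ in their intersection. By Lemma \ref{mono} the extension to $M_1\langle y\rangle$ is $w$-monotone, and we conclude by Zorn's lemma.
\end{proof}

\subsection{Elements with a convergent flow}\label{sec:D}

A \emph{regular system} is a finite infinitesimal tuple $z$ in $M$, containing $\theta$, such that each $\partial z_i$ lies in the ring $k\{z\}[1/\theta]$. This ring is then stable under $\partial$. These rings form a directed family of noetherian subrings of $\cO_w$. Let $D^\circ$ be their union, and put $D=C\cdot D^\circ$.

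\begin{lem}\label{D}
The set $D$ is a model stable under $\partial$, one has $D\cap\cO_w=D^\circ$, and $M$ is a $w$-immediate extension of $D$.
\end{lem}

\begin{proof}
By appending elements $\theta^Nt_i$ to a regular system, one sees that
\begin{equation}\label{eq:closure}
t_1,\dots,t_r\in\cO_w\ \text{ and }\ \partial t_1,\dots,\partial t_r\in D^\circ[t_1,\dots,t_r]\quad\Longrightarrow\quad t_i\in D^\circ .
\end{equation}
In particular $C\cap\cO_w\subset D^\circ$, so $D$ is a ring stable under $\partial$.

Let $g\in D^\circ$ and $c\in C$, with $cg\in\cO_w$. By noetherianity, some $\partial^rg$ is a $D^\circ$-linear combination of $g,\dots,\partial^{r-1}g$. The elements $c\,\partial^ig$ lie in $\cO_w$ by monotonicity. Hence \eqref{eq:closure} gives $cg\in D^\circ$. Thus $D\cap\cO_w=D^\circ$, and every nonzero element of $D$ is a constant times a $w$-unit $g\in D^\circ$.

The equation $\partial(g^{-1})=-g^{-2}\partial g$ and \eqref{eq:closure} show that $D$ is a field. Similarly, if $h\in M$ and $h^j\in D^\times$, then $\partial h/h\in D^\circ$, and so $h\in D$. Thus $vD$ is divisible. Infinitesimal elements of $D$ can be appended to regular systems, so $D$ is closed under convergent series. By Lemma \ref{crit} it is a model. It contains $C$, and it contains $\kappa$ by \eqref{eq:closure} and Lemma \ref{M}(4).
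\end{proof}

For $P\in\cO_D\{Z_0,\dots,Z_r\}$ and $u\in\fm_w$, write $P[u]=P(u,\partial u,\dots,\partial^ru)$.

\begin{lem}\label{hensel}
Suppose that $P(0)\in\fm_w$, and that the linear coefficients $\ell_0,\dots,\ell_r$ of $P$ do not all lie in $\fm_w$. Then for each $u\in\fm_w$ there is $u^*\in D$ with $w(u-u^*)\geq w(P[u])$.
\end{lem}

\begin{proof}
We first find a zero of $P$ in $M$. By monotonicity, for $u,u'\in\fm_w$,
$$
P[u']-P[u]\equiv\sum_i\ell_i\,\partial^i(u'-u)\mod (u'-u)\fm_w .
$$
Put $B_u=u+P[u]\cO_w$. If $u'\in B_u$, then $B_{u'}\subset B_u$. By spherical completeness and Zorn's lemma, $B_u$ contains a minimal set $B_{u^*}$. Suppose that $P[u^*]\neq0$. Take $c\in C$ with $w(c)=w(P[u^*])$, and $t\in\kappa$ with $\sum\ell_i\partial^it\equiv-P[u^*]/c$ modulo $\fm_w$. Then $B_{u^*+ct}$ is strictly smaller. Hence $P[u^*]=0$.

We now show that $u^*\in D$. Let $d$ be the largest index with $w(\ell_d)=0$. Choose $\eta\in C$ such that $2w(\eta)$ is positive and less than the values of $u^*$, of $P(0)$ and of the $\ell_i$ with $i>d$. (If $w$ is trivial, then $u^*=0$ and there is nothing to prove.) Put $u^*=\eta^2t$. After division by $\ell_d\eta^2$ the equation reads
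$$
\partial^dt=\sum_{i<d}\beta_i\,\partial^it+\beta\,Q(\eta t,\dots,\eta\,\partial^rt),
\qquad\beta,\beta_i\in D^\circ,\quad Q\in\cO_D\{Z\}.
$$
Take a regular system $z$ which contains the infinitesimal parameters of $Q$ and whose ring contains $\beta$ and the $\beta_i$. Take $N$ such that $\theta^N\beta$, $\theta^N\beta_i$ and $\theta^N\partial z_i$ all lie in $k\{z\}$. Put
$$
\partial_1=\theta^N\partial,\qquad t_j=\partial_1^j(\theta^Nt),\qquad\zeta=\eta/\theta^{N(r+1)}.
$$
The $t_j$ and the constant $\zeta$ lie in $\fm_w$. Append $\zeta$ to $z$. There are then convergent series $H_i$ and $G$ over $k$ with $\partial_1z_i=H_i(z)$ and
\begin{equation}\label{eq:fast}
t_d=G(z,t_0,\dots,t_{d-1},\zeta t_d,\dots,\zeta t_r).
\end{equation}

We lower the order of this equation to $d$ by constructing its slow manifold. Take variables $Z$, $T=(T_0,\dots,T_{d-1})$ and $W$. For $\Psi\in k\{Z,T,W\}$ put
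$$
\nabla_\Psi=\sum_iH_i\frac{\partial}{\partial Z_i}+\sum_{j<d-1}T_{j+1}\frac{\partial}{\partial T_j}+\Psi\frac{\partial}{\partial T_{d-1}},
$$
where only the first sum occurs if $d=0$. We claim that there is $\Psi$ with
\begin{equation}\label{eq:slow}
\Psi=G\bigl(Z,T,W\Psi,W\nabla_\Psi\Psi,\dots,W\nabla_\Psi^{r-d}\Psi\bigr).
\end{equation}
Choose a real number $\rho>0$ such that $G$ and the $H_i$ converge on the closed polydisc of radius $\rho$, and let $B$ bound their Gauss norms there. Work in the Tate algebra with radius $\rho$ for $Z,T$ and radius $\rho'$ for $W$. Because the norm is non-archimedean, the partial derivatives in $Z$ and $T$ have operator norm at most $1/\rho$. So, on the ball $\|\Psi\|\leq B$, the maps $\Psi\mapsto\nabla_\Psi^j\Psi$ are bounded and Lipschitz, with constants independent of $\rho'$. For small $\rho'$ the right side of \eqref{eq:slow} is therefore a contraction of this ball. This proves the claim.

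Write $\Phi_*$ for the value of a series $\Phi$ at $(z,t_0,\dots,t_{d-1},\zeta)$, and let $\varepsilon=t_d-\Psi_*$. The chain rule gives $\partial_1(\Phi_*)\equiv(\nabla_\Psi\Phi)_*$ modulo $\varepsilon\cO_w$. This ideal is stable under $\partial_1$. By induction, $t_{d+j}\equiv(\nabla_\Psi^j\Psi)_*$ modulo $\varepsilon\cO_w$. Subtracting \eqref{eq:slow} from \eqref{eq:fast} yields $\varepsilon\in\zeta\varepsilon\cO_w$, so $\varepsilon=0$. Thus $(z,t_0,\dots,t_{d-1})$ is a regular system, and its ring contains $t_0$. Hence $u^*\in D$.
\end{proof}

\begin{prop}\label{regular}
If $y\in M\setminus D$, then $y,\partial y,\partial^2y,\dots$ are independent over $D$. Consequently, if $F'$ has finite dimension over its constants, then $F'\subset D$.
\end{prop}

\begin{proof}
By Lemma \ref{D}, the set $w(y-D)$ has no largest element. Consider pairs $(a,b)\in D\times C^\times$ with $w(y-a)>w(b)$. To \emph{shrink} a pair means to replace it by one with larger $w(b)$. For each pair, $u=(y-a)/b$ and all its derivatives lie in $\fm_w$. Put $D_r=D\langle y,\dots,\partial^{r-1}y\rangle$. We prove by induction on $r$ the following statement, which is trivial for $r=0$.
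\begin{itemize}
\item[$(*_r)$] The elements $y,\dots,\partial^{r-1}y$ are independent over $D$. After shrinking, any given nonzero element of $D_r$ is the value at $(u,\dots,\partial^{r-1}u)$ of a unit of $D\{Z_0,\dots,Z_{r-1}\}$.
\end{itemize}
By independence and Lemma \ref{series}, a series is determined by this value. So $(*_r)$ also says that every nonzero series in these variables becomes a unit after shrinking.

Assume $(*_r)$. We claim that there is no $g\in D_r$ with
\begin{equation}\label{eq:g}
w(\partial^ry-g)\geq w(y-a)\qquad\text{for all }a\in D.
\end{equation}
Suppose otherwise. Write $\partial^ry-g=P(u,\dots,\partial^ru)$, where $P\in D\{Z_0,\dots,Z_r\}$ and $\partial P/\partial Z_r=b$. After shrinking, each partial derivative of $P$ is zero or a unit. Let $c$ be a linear coefficient of $P$ with least $v(c)$. Then $v(c)\leq v(b)$, and $(P-P(0))/c$ lies in $\cO_D\{Z\}$. By \eqref{eq:g}, the value of $P/c$ at $(u,\dots,\partial^ru)$ lies in $\fm_w$, and hence so does $P(0)/c$. Lemma \ref{hensel}, applied to $P/c$, gives $u^*\in D$ with
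$$
w(y-a-bu^*)\geq w(b)-w(c)+w(\partial^ry-g)\geq w(\partial^ry-g).
$$
By \eqref{eq:g} this would be the largest element of $w(y-D)$. The claim follows.

On the other hand, $w(\partial^ry-\partial^ra)\geq w(y-a)$ for all $a\in D$. So every approximation of $\partial^ry$ from $D_r$ is improved by some $\partial^ra$. Hence $\partial^ry\notin D_r$, and Lemma \ref{simple}(1) applies. A nonzero element of $D_{r+1}$ is the value of a unit $f\in D_r\{Z\}$ at some $(\partial^ry-g)/b_1$, with $g,b_1\in D_r$. Shrink until $w(b)>w(\partial^ry-g)$. Then this argument equals $\epsilon_1+\epsilon_2\,\partial^ru$ with $\epsilon_1,\epsilon_2$ infinitesimals of $D_r$. Applying $(*_r)$ to $\epsilon_1$, $\epsilon_2$ and the parameters of $f$ gives $(*_{r+1})$.
\end{proof}

\subsection{Long flows and first integrals}\label{sec:flow}

Let $E$, $F$ and $\delta$ be as in Theorem \ref{rect}, and let $y_1,\dots,y_n$ be a basis of $F$ over $E$. Call $\lambda\in F^\times$ \emph{large} if $v(\lambda\,\delta g)<v(g)$ for some $g\in F$.

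\begin{prop}\label{flow}
For each finite tuple $x$ in $F$ there is a large $\lambda\in E$ such that the entries of $\exp(S\lambda\delta)x$ lie in $F\{S\}$.
\end{prop}

\begin{proof}
First we obtain convergence for a short time. Apply Lemma \ref{simple}(1) to $y_n,\dots,y_1$ in turn. This gives infinitesimals $z_i=(y_i-a_i)/b_i$, with $b_i\in E$ and $a_i\in E\{z_1,\dots,z_{i-1}\}$, such that $E\{z\}$ contains $x$ and all $\delta y_i$. By induction on $i$ it contains all $\delta z_i$. Append to $z$ the infinitesimal parameters of the series involved. For a suitable $\rho\in E^\times$, Lemma \ref{cauchy} applies to $\rho\delta$. Thus $\exp(S\delta)x$ is the series of a definable function $\gamma$ on a neighbourhood of $0$, convergent on $\rho\fm$. If $\rho$ is large we are done, so suppose that it is not.

The set $J=\{v(g)-v(\delta g)\mid\delta g\neq0\}$ has no largest element, because $v(g)$ can be increased by subtracting an element of $E$. So $J$ consists of values of large elements. In an elementary extension, choose $\tau$ such that $v(\tau)$ is greater than the values of all large elements, and less than the other values in $vF$. Put $F'=F\langle\tau\rangle$, and define $\partial$ on $F'$ by $\partial|_F=\tau\delta$ and $\partial\tau=0$. By Lemma \ref{mono}, $\partial$ is $v$-monotone. Its constants contain $E\langle\tau\rangle$, which has value group $vF'$.

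Take $M$ and $\theta$ as in Lemma \ref{M}. By Proposition \ref{regular}, $x$ lies in $D$. By Lemma \ref{cauchy}, there is $N$ such that, with $\lambda_0=\theta^N\tau$,
$$
\gamma(\lambda_0S)=\exp(S\theta^N\partial)x=c\,f(\epsilon,S).
$$
Here $f$ is a tuple of convergent series over $k$, $c\in M$, and $\epsilon$ is infinitesimal. Since $Nv(\theta)$ is less than every positive element of $vF'$, every $\lambda\in F^\times$ with $v(\lambda)\leq v(\lambda_0)$ is large.

It remains to descend to $F$. Fix a standard ball around $0$ on which $f$ converges. Let $\Sigma$ be the set of all $\ord\lambda$ for which there are $c'$, and $\epsilon'$ in the range of convergence, such that $\gamma(\lambda s)=c'f(\epsilon',s)$ for all $s$ near $0$. This set is $F$-definable, and in $M$ it contains $\ord\lambda_0$. Either it is unbounded below, or it has a least element, which lies in $\ord F^\times$. In both cases it contains $\ord\lambda$ for a large $\lambda\in F$ with witnesses $c',\epsilon'$ in $F$. Expanding $f$ at the residue of $\epsilon'$ shows that the entries of $\gamma(\lambda S)$ lie in $F\{S\}$. Finally, replace $\lambda$ by an element of $E$ with the same value.
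\end{proof}

\begin{proof}[Proof of Theorem \ref{rect}]
Let $B$ be the matrix of partial derivatives of the $\delta y_i$ with respect to the basis $y$. Apply Proposition \ref{flow} to the entries of $y$ and $B$. We may replace $\delta$ by $\lambda\delta$, so that $1$ is large. Write $g(S)=\exp(S\delta)g$, and let
$$
\cC=\{g\in F\mid g(S)\in F\{S\}\}.
$$
This ring is stable under $\delta$. It contains $E$ and the entries of $y$ and $B$.

Suppose that $g(S)$ is a unit for every nonzero $g\in\cC$. Then $\cC$ is a field closed under convergent series, so $\cC=F$ by Lemma \ref{crit}. But then $v(\delta g)\geq v(g)$ for all $g\in F$, although $1$ is large. So there is $g\in\cC$ with $g(S)=ch$, where $\bar h$ has a zero of some order $j\geq1$ at the origin. Replacing $g$ by $\delta^{j-1}g$, we may assume that $j=1$. Then $g(S)$ has a simple zero $\sigma\in\fm_F$. For every $f\in\cC$ the chain rule gives
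$$
\delta\bigl(f(\sigma)\bigr)=f'(\sigma)(1+\delta\sigma).
$$
Taking $f=g$ shows that $s=-\sigma$ satisfies $\delta s=1$. Taking $f=y_i$ then shows that $y_i(\sigma)\in F_0$.

It remains to see that $\sigma$ and the $y_i(\sigma)$ generate $F$ over $E$. Let $\delta'$ be a derivation of $F$ over $E$ which kills them. Let $\eta(S)\in F\{S\}^n$ be obtained by applying $\delta'$ to the coefficients of $y(S)$. Then $\eta(\sigma)=0$, and $\eta$ satisfies the variational equation $\eta'(S)=B(S)\eta(S)$. So all derivatives of $\eta$ vanish at $\sigma$, and $\eta=0$ by Lemma \ref{series}. Thus $\delta'y=\eta(0)=0$, and $\delta'=0$.
\end{proof}

\begin{remark}\label{rem}
Given finitely many $g\in F^\times$, Lemma \ref{simple}(1) now provides $a\in F_0$ and $b\in E$, with $v(s-a)>v(b)$, such that $g=f((s-a)/b)$ for units $f\in F_0\{Z\}$. Then
$$
\exp(S\delta)g=f\bigl((s-a+S)/b\bigr)
$$
is a unit of $F\{S/b\}$, and its value at $S=a-s$ lies in $F_0$.
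\end{remark}

\section{The coding of definable equivalence relations}\label{sec:proof}

\subsection{}

Both main theorems follow from a statement about a single imaginary element, that is, a single class in a saturated model.

\begin{maintheorem}\label{main3}
Let $K$ be a sufficiently saturated and homogeneous model of $\cT$, and let $e\in K^{\rm eq}$. There is a finite tuple $\gamma\in\dcl(e)$ in the value group $\ord K^\times$ with the following property. For every tuple $u$ in $K^\times$ with $\ord u=\gamma$, there is a tuple $\ell$ in the geometric sorts such that
$$
\dcl(e,u)=\dcl(\ell,u).
$$
\end{maintheorem}

\begin{proof}[Proof of Theorems \ref{main2} and \ref{main1}]
For a class $e$ and each $u$, Theorem \ref{main3} provides a $\emptyset$-definable function giving $\ell$ from $(e,u)$, and one giving $e$ from $(\ell,u)$. By compactness finitely many such pairs serve for all $u$ with $\ord u=\gamma$. We combine them by recording the index of the first pair that works. That these data work is a definable condition on $e$. A second application of compactness, now in $e$, gives Theorem \ref{main2}.

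Next let $e$ be a class of a $\emptyset$-definable equivalence relation in a saturated model of $\cT^+$. By Proposition \ref{polydisc} below, this class contains a nonempty $\cL$-definable set whose code $e'$ is algebraic over $e$ in the sense of $\cL^+$. Clearly $e$ is definable from $e'$. Apply Theorem \ref{main3} to $e'$, with $u$ in the image of $\cs$. We get a geometric tuple $(\ell,u)$ which is algebraic over $e$ and which defines $e$. By Theorem \ref{hmr}, the finite set of its conjugates over $e$ has a geometric code. This code is interdefinable with $e$, and Theorem \ref{main1} follows by compactness.
\end{proof}

The proof of Theorem \ref{main3} needs two preparations: a canonical piece of a class, and good coordinates for its tangent lattice.

\subsection{Polydiscs}

The following notion is an analytic version of the multiballs of \cite[Appendix]{HMR} and \cite{Ng}. In this subsection $K$ is a sufficiently saturated and homogeneous model of $\cT$ or of $\cT^+$, definability refers to that theory, and $A=\acl(A)$ is a small set.

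\begin{defn}
A \emph{polydisc} is a convergent map $\psi:U\to K^n$ on a standard ball $U\subset K^d$, $d\geq0$, for which there are indices $i_1<\dots<i_d$ with
$$
\psi_{i_j}(z)=h_j(z_1,\dots,z_{j-1})+b_jz_j,\qquad b_j\in K^\times .
$$
It is injective. Its \emph{tangent lattice} at the point $\psi(z)$ is the $R$-module $\psi'(z)R^d\subset K^n$, of rank $d$.
\end{defn}

\begin{lem}\label{canonical}
If the image of a polydisc $\psi$ is $A$-definable, then so is $\psi(V)$ for every standard ball $V\subset U$, and so is the family of tangent lattices.
\end{lem}

\begin{proof}
Let $\sigma$ be an automorphism of $K$ over $A$. The conjugate polydisc $\psi^\sigma$ has the same image as $\psi$, so $\psi^\sigma=\psi\circ\alpha$ for a bijection $\alpha$ of $U$. Solving for the coordinates one after the other shows that $\alpha$ and $\alpha^{-1}$ are convergent. Hence $\sigma(\psi(V))=\psi(\alpha V)$, where $\alpha V$ is a finite union of standard balls. There are only countably many such unions. By saturation, $\psi(V)$ has finitely many conjugates over $A$, and so it is $A$-definable.

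It follows that $\alpha$ preserves every standard ball. So the local series of $\alpha-\mathrm{id}$ have infinitesimal coefficients, and $\alpha'(z)\in\GL_d(R)$. Therefore $\psi$ and $\psi^\sigma$ have the same tangent lattices.
\end{proof}

\begin{lem}\label{line}
Every nonempty $A$-definable set $Y\subset K$ contains an $A$-definable point or an $A$-definable ball.
\end{lem}

\begin{proof}
Suppose that $Y$ has no $A$-definable point. Some $A$-definable ball $B$ meets $Y$. For any such $B$, the smallest ball containing $B\cap Y$ has at least two maximal proper subballs which meet $Y$. These are $A$-definable, since the residue field of $R$ is finite. We obtain an infinite binary tree of $A$-definable balls meeting $Y$.

By (A3), for any $\cL$-definable function $G$ there is, below each node, a node on which $\ord G$ is constant. By Lemma \ref{qe} and induction on terms, the same is true for $\cL^+$-definable $G$. Apply this to the characteristic function of $Y$.
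\end{proof}

\begin{prop}\label{polydisc}
Every nonempty $A$-definable set $X\subset K^n$ contains the image of a polydisc, and this image can be taken $A$-definable.
\end{prop}

\begin{proof}
By induction there is such a polydisc $\psi:U\to K^{n-1}$ for the projection of $X$. By Lemma \ref{line} and compactness, there is an $A$-definable family which assigns to each nonempty fiber $X_y$ a finite nonempty set $\cB_y$ of points of $X_y$, or of balls of equal radius in $X_y$. By Lemma \ref{canonical} we may shrink $U$. So, by Skolem functions and Lemma \ref{generic}, we may assume that
$$
\cB_{\psi(z)}=\{h_l(z)+bR\mid l=1,\dots,r\},
$$
with $h_l$ convergent and $b\in K$ constant; for points, $b=0$. The set
$$
X_1=\{(\psi(z),t)\mid z\in U,\ t\in h_1(z)+bR\}\subset X
$$
is the image of a polydisc. It suffices to show that it has countably many conjugates over $A$.

By the proof of Lemma \ref{canonical}, a conjugate of $X_1$ has fiber $\tilde h(z)+bR$ over $\psi(z)$, with $\tilde h$ convergent. This fiber belongs to $\cB_{\psi(z)}$. So the sets
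$$
W_l=\{z\in U\mid\tilde h(z)-h_l(z)\in bR\}
$$
cover $U$. On a small standard ball around any point of $U\cap k^d$, write $\tilde h-h_l$ as in \eqref{eq:conv}, with $c=0$ or $f(0,Z)\neq0$. If $c\in b\cO$, then $W_l$ meets that ball in a finite union of standard balls. Otherwise it contains no standard subball of it. By Lemma \ref{generic}, the sets of the first kind already cover the ball. Thus the conjugate is described by a finite partition of $U$ into standard balls and an index $l$ for each part. There are countably many such descriptions.
\end{proof}

\subsection{Lie lattices}

Let $F$ be a model with a coarsening $w$.

\begin{defn}
A \emph{Lie lattice} for $w$ is a finitely generated $\cO_w$-module $\Lambda$ of $w$-monotone derivations of $F$ which is closed under brackets. For a basis $\delta_1,\dots,\delta_d$ of $\Lambda$, put
$$
\cE=\exp(Z_d\delta_d)\cdots\exp(Z_1\delta_1):F\to F[[Z]].
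$$
Let $y\in F^d$, and let $g$ be a $d$-tuple of polynomials over $F$ in $d$ variables. The pair $(y,g)$ is \emph{adapted} to $\Lambda$ if the series $g(\cE y)$ have coefficients in $\cO_w$, and their Jacobian determinant is nonzero modulo $\fm_w$.
\end{defn}

Note that $\cE$ is not applied to the coefficients of $g$.

\begin{lem}\label{basis}
Being adapted does not depend on the basis of $\Lambda$.
\end{lem}

\begin{proof}
Let $\Lambda$ act on the first factor of $F\otimes_kF$, and extend $\cE$ by $\cE(f\otimes c)=c\,\cE f$. Then $g_i(\cE y)=\cE h_i$ for elements $h_i\in F\otimes_kF$ which do not depend on the basis. Any product of elements of $\Lambda$ is a left $\cO_w$-linear combination of the operators $\delta_d^{\alpha_d}\cdots\delta_1^{\alpha_1}$. So, for every $h$, the $\cO_w$-module generated by the coefficients of $\cE h$ is independent of the basis.

Next, $\partial(\cE f)/\partial Z_l=\cE(\tilde\delta_lf)$, where $\tilde\delta_l$ is the conjugate of $\delta_l$ by the product of the first $l-1$ exponentials. Since $\Lambda$ is closed under brackets, the $\tilde\delta_l$ are obtained from the $\delta_j$ by a matrix over $\cO_w[[Z]]$ which is the identity at $Z=0$. So the Jacobian determinant is $\cE(\det(\delta_jh_i))$ times a unit of $\cO_w[[Z]]$. A change of basis multiplies $\det(\delta_jh_i)$ by $a\otimes1$ with $a\in\cO_w^\times$, and $\cE a$ is such a unit too.
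\end{proof}

\begin{prop}\label{adapted}
Let $E\prec F$ have dimension $n$, and suppose that $vE=vF$ has finite rank. Let $\Lambda$ be a Lie lattice for $w$, of rank $d$, consisting of derivations over $E$. Then there are a basis $y_1,\dots,y_n$ of $F$ over $E$ and polynomials $g$ such that $\Lambda y_i=0$ for $i>d$ and $((y_1,\dots,y_d),g)$ is adapted to $\Lambda$.
\end{prop}

\begin{proof}
We use induction on $d$ and, for fixed $d$, on the rank of $w$. The case $d=0$ is trivial. Let $d>0$.

\medskip
{\bf Case 1: $\Lambda\cO_w\not\subset\fm_w$.} This includes the case that $w$ is trivial.

We may assume that $w(\delta_1f)=0$ for some $f\in\cO_w$. By Theorem \ref{rect}, $F=F_0\langle s\rangle$ with $F_0=\ker\delta_1$ and $\delta_1s=1$. Monotonicity gives $w(s-a)\leq0$ for all $a\in F_0$. Take $a,b$ for $f$ as in Remark \ref{rem}. Then
$$
0=w(\delta_1f)\geq w(f)-w(b)\geq-w(s-a),
$$
so $w(s-a)=0$. Replace $s$ by $s-a$. From now on we use in Remark \ref{rem} only pairs with $v(b)\geq v(s)$; they satisfy $w(b)=0$.

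For $j\geq2$ replace $\delta_j$ by $\delta_j-(\delta_js)\delta_1$. Then $\delta_2,\dots,\delta_d$ form a basis of $\{\delta\in\Lambda\mid\delta s=0\}$. This module is closed under brackets and under $[\delta_1,\cdot\,]$. Let $x$ be a basis of $F_0$ over $E$. The matrix $Q=(\delta_jx_i)$, with columns indexed by $j\geq2$, has rank $d-1$, and $\delta_1Q=QB$ for a matrix $B$ over $\cO_w$. It follows that
$$
\exp(S\delta_1)Q=Q\cdot H(S),\qquad H(S)\in\GL_{d-1}(\cO_w[[S]]).
$$
If $Q_0$ is an invertible square submatrix of $Q$ of size $d-1$, then $H(S)=Q_0^{-1}\exp(S\delta_1)Q_0$. Apply Remark \ref{rem} to the entries of $Q$ and $Q_0^{-1}$. The matrices $H(bS)^{\pm1}$ have entries in $F\{S\}$, with coefficients in $\cO_w$. By Lemma \ref{series}, $H(a-s)\in\GL_{d-1}(\cO_w)$. Moreover $Q\cdot H(a-s)$ has entries in $F_0$.

After this change of basis, $\delta_2,\dots,\delta_d$ preserve $F_0$ and kill $s$. Their structure constants lie in $\cO_w$, and in $F_0$ by linear algebra. So they span a Lie lattice on $F_0$. By induction we get $y_2,\dots,y_n$ and $g_2,\dots,g_d$ for it. Add $y_1=s$ and $g_1=Y_1-s$; then $g_1(\cE y)=Z_1$, and the resulting pair is adapted.

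\medskip
{\bf Case 2: $\Lambda\cO_w\subset\fm_w$.}

Choose $\pi\in\fm_w$ whose value generates the smallest nonzero convex subgroup of $wF$. Then $\Lambda[1/\pi]$ is a Lie lattice for the coarsening with ring $\cO_w[1/\pi]$. Take $y$ and $g$ for it by induction, and put $\Phi=g(\cE y_1,\dots,\cE y_d)$. We will keep $y$ and modify $g$.

Let $\cA$ be the union of the rings $F\{\mu Z\}$ for $\mu\in\fm_w$. We claim that $\cE F\subset\cA$. Apply Theorem \ref{rect} to $\delta_j$. Since $\delta_j(s-a)=1\notin\fm_w$, we have $w(s-a)<0$ for all $a\in F_0$. So $1/b\in\fm_w$ in Remark \ref{rem}. Hence $\exp(S\delta_j)$ sends every nonzero element to a unit of some $F\{\mu S\}$, with $\mu\in E\cap\fm_w$. Apply this for $j=1,\dots,d$ in turn, each time to the finitely many parameters of the series obtained so far. The claim follows.

By Lemma \ref{series}, the coefficients of a nonzero $f\in\cA$ have a least $w$-value, say $w(f)$. Moreover, for every $m\in\NN$, some polynomial truncation $f_0$ satisfies
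$$
w(f-f_0)>w(f)+m\,w(\pi).
$$
Here we use that the multiples of $w(\mu)$ exceed any given multiple of $w(\pi)$. So $w$ is a valuation on $\cA$ which extends the Gauss valuation of $F[Z]$, and the reductions of its integral elements are polynomials in $Z$.

After multiplying $g$ by a power of $\pi$, we have $w(\Phi_i)\geq0$ and $w(\Jac\Phi)\leq m\,w(\pi)$ for some $m$. Choose a polynomial map $\Phi_0$ with $w(\Phi-\Phi_0)>2m\,w(\pi)$. Then $w(\Jac\Phi_0)=w(\Jac\Phi)$. By Newton's lemma, in the henselization of the fraction field of $\cA$ there is a tuple $Z'$ with the same residues as $Z$ and with $\Phi_0(Z')=\Phi$. The residues of $Z'$ are algebraically independent over the residue field of $F$, and $F(Z')$ is algebraic over $F(\Phi)$. So the residue field of $F(\Phi)$ has transcendence degree $d$ over that of $F$.

This residue field is generated by the reductions of the integral elements of $F[\Phi]$. Choose $d$ such elements $q_i(\Phi)$ whose reductions are algebraically independent. These reductions are polynomials over a field of characteristic zero, so their Jacobian determinant is nonzero. Hence $q\circ g$ is as required.
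\end{proof}

\subsection{Definable equivalence relations}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $X\subset K^n$ be the equivalence class represented by $e$, and let $A=\acl(e)$. For any point $x$ of $X$, also in an elementary extension, $A$ is contained in $k\langle x\rangle^{\rm eq}$. By Lemma \ref{simple}, the group $A\cap\ord K^\times$ is therefore spanned over $\QQ$ by a finite tuple $\gamma=(\gamma_1,\dots,\gamma_m)$. Since the value group is ordered, $\gamma\in\dcl(e)$. Let $\ord u=\gamma$. By Proposition \ref{polydisc} there is a polydisc $\psi:R^d\to X$ with $A$-definable image.

\medskip
{\bf Step 1: a generic point.}

Let $\theta$ be a nonzero infinitesimal in some model, with a compatible system of roots. The elements of $k\langle\theta\rangle$ are convergent Puiseux series in $\theta$. For distinct primes $q_1,\dots,q_{m+d}$, adjoin successively limits of the series
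$$
\sum_{j\geq1}\theta^{\,j+q_i^{-j}}.
$$
By Lemma \ref{simple}(1), an element obtained before the $i$-th step has an expansion whose exponents involve only a bounded power of $q_i$ in their denominators. So the limits are independent over $k\langle\theta\rangle$. Group them into tuples $c'$ and $c$ of lengths $m$ and $d$. The model $\kappa=k\langle\theta,c',c\rangle$ has value group $\QQ v(\theta)$.

Every definable set in the type of $(\theta,c',c)$ over $k$ has nonempty interior. So there is an ultrafilter on $k^{1+m+d}$ which contains these sets and all dense open sets. Identify $(\theta,c',c)$ with the class of the identity map in the corresponding ultrapower of $K$. Then $\kappa$ is residual over $K$, and by Lemma \ref{generic},
\begin{equation}\label{eq:ball}
\text{every $K$-definable set containing $(\theta,c',c)$ contains a standard ball.}
\end{equation}
Put $K'=K\langle\kappa\rangle$ and $\cO_w=\cO[1/\theta]$. Define
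$$
x=\psi(c),\qquad u'=\bigl(u_i(1+c'_i)\bigr)_{i\leq m},\qquad E=k\langle\theta,u'\rangle,\qquad F=E\langle x\rangle .
$$

We claim that $vF=vE$. Let $G(\theta,u',x)$ be a nonzero element of $F$, with $G$ definable without parameters. By Lemma \ref{residual}, its value lies in $v(a)+\QQ v(\theta)$ for some $a\in K^\times$. So $|\ord G-\ord a|\leq N\ord\theta$ for some $N$. Regard $G$ as a $K$-definable function of $(\theta,c',c)$. By \eqref{eq:ball} and Lemma \ref{generic}, there is a standard ball inside $\varpi R^{1+m+d}$ on which this inequality holds and $\ord G$ is constant. Evaluation at a point over $k$ with nonzero first coordinate shows that the constant lies in $\ord a+\ZZ$.

The image of this ball in the coordinates $(\theta,u',x)$ is $A$-definable. For $x$ this is Lemma \ref{canonical}. For $u'$ it holds because $u_i$ times a standard ball in $R^\times$ has finitely many conjugates over $\gamma_i$. Hence $\ord a\in A$, and $v(a)$ is a rational combination of the $v(u_i)=v(u_i')$. This proves the claim.

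\medskip
{\bf Step 2: the Lie lattice of the class.}

Put $K_1=K\langle\theta,c'\rangle$. Let $\partial_1,\dots,\partial_d$ be the derivations of $K'$ over $K_1$ dual to the basis $c$. They commute, and they are $w$-monotone by Lemma \ref{residual}. So they span a Lie lattice $\Lambda'$ on $K'$.

By Lemma \ref{canonical}, the tangent lattice $\psi'(c)R^d$ is definable over $A$ and $x$. It therefore has a basis $\xi_1,\dots,\xi_d$ in the model $k\langle x\rangle$. Let $\delta_j$ be the $R$-linear combination of the $\partial_l$ with $\delta_jx=\xi_j$. The $\delta_j$ form a basis of $\Lambda'$. They kill $E$, they preserve $F$, and their restrictions to $F$ are linearly independent. Their structure constants lie in $\cO_w$, and in $F$ by linear algebra. So they span a Lie lattice on $F$, consisting of derivations over $E$.

Take $y$ and $g$ from Proposition \ref{adapted}. Write $y=Y(x)$ and $x=Y^*(y)$, where $Y$ and $Y^*$ are definable over $\theta$ and $u'$. By Lemma \ref{basis}, applied in $K'$, the pair $((y_1,\dots,y_d),g)$ is also adapted for $\cE=\exp(\sum Z_l\partial_l)$. Moreover $\cE y_i=y_i$ for $i>d$.

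\medskip
{\bf Step 3: back to a standard ball.}

By Lemma \ref{residual}, the balls $c_l+\theta^NR$, $N\in\NN$, have no common point in $K_1\langle c_1,\dots,c_{l-1}\rangle$. They have centers in $k\langle\theta\rangle$. This has two consequences. First, by (A3), these balls determine the type of $c$ over $K_1$. So each $K_1$-definable set containing $c$ contains some $c+\theta^NR^d$. Second, by repeated use of Lemma \ref{simple}(1), we have $y=f((c-a)/\theta^N)$ for some $N$, some $a\in k\langle\theta\rangle^d$ and a tuple $f$ in $K_1\{Z\}$.

The last identity, and the identity $Y^*Y\psi(c)=\psi(c)$, therefore persist on a ball $c+\theta^NR^d$. So, for large $N$, the function $Y\psi(c+\theta^NZ)$ on $R^d$ is given by the series $(\cE y)(\theta^NZ)$, whose entries lie in $K'\{Z\}$. In particular $Y_i\psi$ is constant on this ball for $i>d$. Put
$$
h=g\circ(Y_1,\dots,Y_d)\circ\psi .
$$
The series $h(c+\theta^NZ)$ has coefficients in $\cO_w$, and $(\Jac h)(c+\theta^NZ)$ has a coefficient which is a $w$-unit. By Lemma \ref{series} there is a point $z_0\in c+\theta^Nk^d$ of the ball with $h'(z_0)\in\GL_d(\cO_w)$. Composing $g$ with the inverse of this matrix, we get
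$$
h(z_0+W)=h(z_0)+W+\theta^{-N_1}r(W/\theta^N)
$$
for some $N_1$, where $r$ is a tuple in $\cO_{K'}\{Z\}$ of order at least two. For $N_2>N_1+2N$, the map $h$ thus sends $V=z_0+\theta^{N_2}R^d$ isometrically onto a ball.

We have shown that there exist a ball $V\subset R^d$ of valuative radius $N_2\ord\theta$, and a polynomial map $g$ of a certain degree, such that
\begin{itemize}
\item[(i)] $Y^*Y\psi=\psi$ on $V$,
\item[(ii)] $Y_i\psi$ is constant on $V$ for $i>d$,
\item[(iii)] $h$ maps $V$ isometrically onto a ball.
\end{itemize}
The existence of $V$ and $g$ is a $K$-definable condition on $(\theta,c')$. By \eqref{eq:ball} it holds for some values of $\theta\neq0$ and $c'$ in $k$. Fix these values and work in $K$ again. Now $Y$ and $Y^*$ are definable over $u$, and $V$ is a standard ball.

\medskip
{\bf Step 4: the code.}

By (iii), the polynomial map $g:K^d\to K^d$ is dominant. Outside a proper algebraic subset of $K^d$ its fibers are finite, and they are covered by the values of finitely many semi-algebraic maps. The preimage of that subset under $h$ has empty interior in $V$. By Lemma \ref{generic}, there are a standard ball $V_1\subset V$ and a semi-algebraic map $\chi$ such that
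$$
(Y_1,\dots,Y_d)\circ\psi=\chi\circ h\qquad\text{on }V_1 .
$$
Since $h(V_1)$ is a ball, this and (ii) show that $Y(\psi(V_1))$ is semi-algebraic. By Theorem \ref{hmr} it has a geometric code $\ell_0$.

The set $\psi(V_1)$ is $A$-definable by Lemma \ref{canonical}, so $\ell_0\in\acl(e,u)$. By (i), the nonempty subset $\psi(V_1)$ of the class $X$ is definable from $\ell_0$ and $u$, so $e\in\dcl(\ell_0,u)$. Let $\ell$ be a geometric code for the finite set of conjugates of $\ell_0$ over $(e,u)$. Then $\dcl(e,u)=\dcl(\ell,u)$, as required.
\end{proof}

\end{document}
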